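\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{example}[dfn]{Example}
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{lem}[dfn]{Lemma}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\HH{{\mathcal H}}
\newcommand\KK{{\mathcal K}}
\newcommand\DD{{\mathcal D}}
\newcommand\FF{{\mathcal F}}
\newcommand\OO{{\mathcal O}}
\newcommand\Diff{{\rm Diff}}
\newcommand\Hom{{\rm Hom}}
\newcommand\Ind{{\rm Ind}}
\newcommand\tG{\widetilde{G}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Unitary representations of diffeomorphism groups]
{Classification of unitary representations of groups of $C^1$ diffeomorphisms}
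\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all continuous unitary representations of the group of $C^1$ diffeomorphisms
of a closed manifold, with no finiteness assumption. Each of them is a direct sum of spaces
of tensor fields depending on finitely many points, and the unitary dual is the disjoint
union of the unitary duals of explicit finite-dimensional Lie groups. For the proof we attach
to any unitary representation of the smooth diffeomorphism group a spectral measure on the
closed subsets of the manifold, and show that $C^1$ continuity forces it to live on finite sets.
This fails in every H\"older topology $C^{1+\alpha}$.
\end{abstract}

\maketitle

\section{Introduction.}

In 2013 Billig and Futorny \cite{BF} classified the simple modules with finite-dimensional weight
spaces over the Lie algebra $W_n$ of vector fields on a torus. Apart from the modules of highest
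weight type, they are the modules of tensor fields and their quotients. The case of the circle is
due to Mathieu \cite{Mat}, and the affine space was later treated by Grantcharov--Serganova \cite{GS}.

These theorems answer special cases of a general question: which representations of the symmetries
of a manifold come from its tensor bundles? Their hypothesis requires a large torus action, which
most manifolds lack, and it already excludes the tensor product of two modules of tensor fields.

For unitary representations of diffeomorphism groups the question goes back to the 1970s.
Goldin \cite{Go}, Kirillov \cite{Kir}, Vershik--Gelfand--Graev \cite{VGG} and
Goldin--Menikoff--Sharp \cite{GMS} constructed representations on bundles over spaces of
configurations. Other representations arise from Ismagilov's measures on convergent sequences
\cite{Ism1} and from Shavgulidze's quasi-invariant measures on groups of diffeomorphisms \cite{Sha}.

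The classification results known to us put a condition on the representation. Ismagilov \cite{Ism2}
assumes, among other things, that some vector is fixed by the volume preserving subgroup.
Janssens--Niestijl \cite{JN} assume positivity of energy and show that in dimension at least two
the identity component then acts trivially. We know of no description of the whole unitary dual of
a group $\Diff^r(M)$, $r\ge 1$.

Here we give such a description for $r=1$ and every closed manifold $M$. This is the natural
class of smoothness for tensor fields, since their transformation law involves one derivative.

The strategy is suggested by \cite{BF}, where a cuspidal module is covered by a module with
an action of the algebra of functions. We find that a unitary representation $\pi$ carries an
action of functions itself. Let $P(U)$ be the projection onto the vectors fixed by the
isotopies supported in an open set $U$. We prove that
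$$P(U)P(V)=P(U\cup V)\quad\text{for all } U, V.$$
These projections therefore define a random closed set $X\subset M$, the {\it support} of $\pi$.
This part holds for the smooth group as well.

The main step is to prove that $X$ is finite. At the outset it is not even clear that $P(U)\neq0$
for a small ball $U$. Let $h_{x,r}$ be a standard diffeomorphism of the ball $B(x,r)$ that shrinks
$B(x,r/2)$ by the factor two. For a dense set of vectors $w$, almost all $x$ and small dyadic $r$ we show that
\begin{equation}
\| w-P(B(x,r/2))w\|\le 2\sum_{i=0}^\infty \|\pi(h_{x,2^{-i}r})w-w\| ,
\label{key}
\end{equation}
and that the series converges. The convergence rests on the scale invariance of the $C^1$ norm.

Let us describe the representations that appear in the answer. Put $n=\dim M$.
Diffeomorphisms act on $k$-tuples of frames at distinct points of $M$. This leads to a Lie group $L_k$,
locally isomorphic to $GL_n(\R)^k$, which also records permutations and braiding of the points.
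A unitary representation $\sigma$ of $L_k$ defines a bundle over the space of $k$-point subsets of $M$,
and $T_k(\sigma)$ is the space of square integrable half-densities with values in this bundle.
For $k=1$ we get the usual tensor fields, with a fiber that may be infinite-dimensional.

We write $\tG$ for the universal cover of the identity component of $\Diff^1(M)$.

\begin{thm} (cf.\ Theorem \ref{main} and Corollary \ref{schur})
Let $M$ be a closed connected manifold, and let $G$ be an open subgroup of $\Diff^1(M)$ or the group $\tG$.

$\bullet$ Every continuous unitary representation of $G$ is equivalent to $\bigoplus_{k\ge0}T_k(\sigma_k)$,
and the representations $\sigma_k$ of the groups $L_k$ are unique up to equivalence.

$\bullet$ The irreducible ones are exactly the $T_k(\sigma)$ with $\sigma$ irreducible.

$\bullet$ If $n\ge3$, then $\tG$ is of type I if and only if $\pi_1(M)$ is virtually abelian. In this case
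its irreducible representations are the finite tensor products of Schur functors of pairwise
inequivalent irreducible representations $T_1(\sigma)$.
\end{thm}

The theorem makes no claim about representations that are continuous only in a finer topology.
For every $\alpha>0$ there is a $C^{1+\alpha}$ continuous representation with infinite support
(Example \ref{holder}), so the exponent $1$ cannot be raised.

Several of our tools are classical. We use shortest vectors of convex hulls as in Alaoglu--Birkhoff
\cite{AB}, and we study fixed vectors through weak limits in the spirit of Olshanski's semigroup
method (see \cite{Ner}). Lemma \ref{czero} is close to Megrelishvili's theorem \cite{Meg} on
homeomorphisms of an interval. The inequality \eqref{key} is a quantitative Mautner argument,
and Proposition \ref{tight} uses Hellinger integrals as Kakutani \cite{Kak} does. In Section 5 the fiber is recovered
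as in \O rsted's proof \cite{Ors} of the imprimitivity theorem.

Section 2 introduces the groups $L_k$ and the representations $T_k(\sigma)$. The support is constructed
in Section 3 and proved to be finite in Section 4. Section 5 identifies the representations with a $k$-point
support, and Section 6 contains the classification and its consequences.

\section{Groups of diffeomorphisms and their tensor representations}

Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge1$ with a Riemannian distance $d$.
With the $C^1$ topology, $\Diff^1(M)$ is a locally contractible Polish group. We denote by $G$ an open
subgroup of it, or the group $\tG$. In the second case a diffeomorphism close to the identity is identified
with its lift close to $1$, and isotopies and flows are lifted continuously. The elements that act by
smooth diffeomorphisms form a dense subgroup $G^\infty$.

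A {\it representation} will mean a strongly continuous unitary representation on a separable Hilbert space.
Separability is harmless, since cyclic representations of $G$ are separable.

For an open set $U\subset M$ let $G(U)\subset G^\infty$ be the group of endpoints of smooth isotopies that start
at $1$ and are supported in a compact subset of $U$. Clearly $gG(U)g^{-1}=G(gU)$ for $g\in G^\infty$.

\begin{lem}\label{basic}
(1) If $U=\bigcup U_i$, then the flows of smooth vector fields compactly supported in the sets $U_i$
generate a subgroup of $G(U)$ that is dense in the $C^\infty$ topology.

(2) There is a neighborhood $\OO$ of $1$ such that, for every $U$, each $g\in\OO$ with support in $U$ lies in $\overline{G(U)}$.

(3) A finite $G(U)$-invariant measure on $M$ vanishes on $U$.
\end{lem}
\begin{proof}
For (1), approximate a time-dependent vector field by piecewise constant ones, and use a partition of unity
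and the Trotter formula. For (2), write $g(x)=\exp_x\xi(x)$ with a $C^1$-small field $\xi$, approximate $\xi$
by smooth fields $\xi'$ supported in $U$, and use the isotopies $x\mapsto\exp_x t\xi'(x)$.
Part (3) holds because a small ball in $U$ has infinitely many disjoint images under $G(U)$.
\end{proof}

Fix a smooth function $\theta$ on $\R^n$ that equals $1$ on $[-\frac12,\frac12]^n$ and is supported in $(-2,2)^n$.

Let $Y_k$ be the manifold of $k$-point subsets of $M$, $k\ge0$. The group $G$ acts on it transitively and with
continuous local sections. Choose $o_k\in Y_k$ and a frame at each of its points, all these frames lying in one component
of the frame bundle. Let $H_k$ be the stabilizer of $o_k$. Taking differentials gives a homomorphism
$$D_k: H_k\rightarrow \Gamma_k=GL_n(\R)\wr S_k .$$
Let $N_k$ be the identity component of $\ker D_k$, and put $L_k=H_k/N_k$. In particular, $L_0=\pi_0(G)$.

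\begin{lem}\label{Nk}
The group $N_k$ is the closure of $G(M\setminus o_k)$, and it is open in $\ker D_k$.
The group $L_k$ is a Lie group locally isomorphic to $GL_n(\R)^k$.
\end{lem}
\begin{proof}
The closure of $G(M\setminus o_k)$ is a connected subgroup of $\ker D_k$. Let $g\in\ker D_k$ be close to $1$.
In a chart centered at a point of $o_k$ we have $g(x)=x+u(x)$ with $u(0)=0$ and $Du(0)=0$.
Replace $u$ by $(1-\theta(x/r))u$ at each such point. As $r\to0$, the resulting diffeomorphisms tend to $g$ in
$C^1$, and they lie in the closure of $G(M\setminus o_k)$ by Lemma \ref{basic}(2). So this closure is open in
$\ker D_k$ and equals $N_k$. Finally, the maps $x\mapsto x+\theta(x/r)(A-I)x$, with $r$ small and fixed,
give a continuous local section of $D_k$.
\end{proof}

Fix a smooth positive measure $\lambda$ on $Y_k$, and let $J(g,y)>0$ be the Jacobian of $g\in G$ at $y\in Y_k$.

\begin{dfn}
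Let $(\sigma,\KK)$ be a representation of $L_k$. The {\it tensor representation} $T_k(\sigma)$ acts on the
$L^2(\lambda)$-sections of the Hilbert bundle $G\times_{H_k}\KK\rightarrow Y_k$ by
$$(gf)(gy)=J(g,y)^{-1/2}\, g\cdot f(y).$$
\end{dfn}
It is continuous, because $gf\to f$ uniformly as $g\to1$ when $f$ is a continuous section with compact support.

For $G=\tG$ the groups $L_k$ can be described without reference to diffeomorphisms. The $k$-tuples of frames at
distinct points form a principal $\Gamma_k$-bundle over $Y_k$. Let $F_k$ be its component containing the chosen frames.

\begin{prp}\label{Lk}
Let $G=\tG$.

(1) The space $G/N_k$ is the universal cover of $F_k$, and $L_k$ is the group of all lifts to this cover
of the elements of $\Gamma_k$ that preserve $F_k$. In particular, $\pi_0(L_k)=\pi_1(Y_k)$.

(2) If $n\ge3$, then $G/N_k$ is the part of $(G/N_1)^k$ that lies over distinct points, and $L_k=L_1\wr S_k$.
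\end{prp}
\begin{proof}
We have $F_k=G/\ker D_k$, and $G\to F_k$ has local sections. By Lemma \ref{Nk}, the map $G/N_k\to F_k$ is a
covering with deck group $\ker D_k/N_k$. Its total space is simply connected, since $G$ is simply connected and $N_k$
is path connected. The right action of $L_k$ covers that of $D_k(H_k)$, which is the stabilizer of $F_k$ in $\Gamma_k$.
This gives (1). For $n\ge3$, the space $F_k$ is obtained from $F_1^k$ by removing finitely many closed submanifolds of
codimension at least three. This does not change the fundamental group, and (2) follows.
\end{proof}

\begin{example}
For the torus $\T^n$ and $G=\tG$ we get $L_1=\Z^n\times\widetilde{GL}{}_n^+(\R)$. An irreducible representation of $L_1$
consists of a character $\beta\in\R^n/\Z^n$ and an irreducible representation $U$ of the second factor.
Up to the shift by half-densities, $T_1(\sigma)$ is the Hilbert space version of the $W_n$-module $T(U,\beta)$ of \cite{BF}.
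Its non-zero weight spaces are copies of $U$.
\end{example}

A spectral measure $E$ on a $G$-space is {\it equivariant} if $\pi(g)E(A)\pi(g)^{-1}=E(gA)$.

\begin{lem}\label{ac}
Let a group act on a manifold so that near every point, in some chart, all small translations are realized by
elements of the group. Then an equivariant spectral measure vanishes on Lebesgue null sets.
\end{lem}
\begin{proof}
Let $A$ be a null set in a small box. By Fubini's theorem and separability, $E(A+a)=0$ for almost all small $a$.
But $E(A+a)$ is conjugate to $E(A)$.
\end{proof}

\section{Supports of unitary representations}

Let $(\pi,\HH)$ be a representation and let $P(U)$ be the projection onto the $G(U)$-fixed vectors. Recall that
$P(U)v$ is the shortest vector in the closed convex hull of $\pi(G(U))v$. Denote by $\FF$ the compact metrizable
space of closed subsets of $M$, with the Hausdorff topology and with $\emptyset$ as an isolated point.

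\begin{thm}\label{support}
There is a unique spectral measure $E$ on $\FF$ such that
$$E\{X : X\cap U=\emptyset\}=P(U)\quad\text{for all open } U\subset M .$$
This measure is equivariant.
\end{thm}

We call the variable $X$ the {\it support} of $\pi$. A property holds {\it almost surely} if the set where it fails
has spectral projection zero. All results of this section remain valid, with the same proofs, for representations of $G^\infty$ that are
continuous in the $C^\infty$ topology.

The following lemma will be used twice.

\begin{lem}\label{convex}
Let $S_t\ni1$, $0<t\le t_0$, be increasing subsets of $G$ with $S_sS_t\subset S_{s+t}$ for $s+t\le t_0$.
Fix $v\in\HH$. Let $w_t$ be the shortest vector in the closed convex hull $C_t$ of $\pi(S_t)v$, and put
$\psi(t)=\|w_t\|^2$. Then
\begin{align}
\|w_s-w_t\|^2&\le\psi(s)-\psi(t) &&\text{for } s\le t, \label{cv1}\\
\|\pi(g)w_t-w_t\|^2&\le4(\psi(t)-\psi(t+s)) &&\text{for } g\in S_s,\ s+t\le t_0. \label{cv2}
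\end{align}
\end{lem}
\begin{proof}
If $s\le t$, then $w_s\in C_t$, so ${\rm Re}\langle w_s-w_t,w_t\rangle\ge0$. This gives \eqref{cv1}.
The midpoint of $w_t$ and $\pi(g)w_t$ lies in $C_{t+s}$, and its squared norm is
$\psi(t)-\frac14\|\pi(g)w_t-w_t\|^2$. This gives \eqref{cv2}.
\end{proof}

Let $S_t(U)$ be the set of all $g\in G(U)$ such that $d(gx,x)\le t$ for every $x$.

\begin{lem}\label{czero}
If $\sup_{g\in S_t(U)}\|\pi(g)w-w\|\to0$ as $t\to0$, then $w$ is fixed by $G(U)$.
\end{lem}
\begin{proof}
Let $B_t=\{|x|<t\}$, $0<t\le1$, be concentric coordinate balls with $\overline{B}_1\subset U$.
By Lemma \ref{basic}(1) it is enough to show that $P(B_1)w=w$. The projections $P(B_t)$ decrease and are left
continuous, so there is a spectral measure $E_0$ on $[0,1]$ with $E_0[t,1]=P(B_t)$. Put $\mu=\langle E_0(\cdot)w,w\rangle$.
Elements of $G(B_t)$ move points by $O(t)$. Hence $P(B_t)w\to w$ as $t\to0$, and $\mu\{0\}=0$.

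A compactly supported smooth diffeomorphism $\phi$ of $(0,1)$ defines a radial diffeomorphism
$$\hat\phi(x)=\phi(|x|)\,x/|x|,\qquad \hat\phi\in G(B_1),$$
and $\pi(\hat\phi)E_0(A)\pi(\hat\phi)^{-1}=E_0(\phi A)$.
Let $0<a<b<1$ be non-atoms of $\mu$ and let $\eps>0$. Divide $[a,b]$ by non-atoms into intervals of length at most $\eps$.
Choose a closed subinterval in the interior of each, so that their union $A$ has $\mu(A)\ge\mu[a,b]-\eps$.
There is a $\phi$, supported in $[a,b]$ and preserving each interval of the division, with $\mu(\phi A)\le\eps$:
it pushes each subinterval close to a non-atom. Then
$$\mu(A)^{1/2}=\|E_0(\phi A)\pi(\hat\phi)w\|\le\eps^{1/2}+\|\pi(\hat\phi)w-w\| .$$
Since $\hat\phi$ moves points by $O(\eps)$, letting $\eps\to0$ gives $\mu[a,b]=0$.
Thus $\mu$ is concentrated at $1$, as required.
\end{proof}

\begin{prp}\label{commute}
For all open sets $U$ and $V$ we have $P(U)P(V)=P(U\cup V)$.
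\end{prp}
\begin{proof}
Let $v=P(V)v$, and apply Lemma \ref{convex} to the sets $S_t(U)$. The function $\psi$ is monotone and bounded, so by
\eqref{cv1} the vectors $w_t$ converge as $t\to0$ to some $w\in\bigcap C_t$. For $g\in S_t(U)$, \eqref{cv2} gives
$$\|\pi(g)w-w\|\le2\|w-w_t\|+2(\psi(t)-\psi(2t))^{1/2},$$
and the right side tends to zero. By Lemma \ref{czero}, $w=P(U)w$. As $P(U)$ is constant on $C_t$, we get $w=P(U)v$.

Let $V'$ be open with $\overline{V'}\subset V$. For small $t$ and $g\in S_t(U)$ we have $gV\supset V'$, so $\pi(g)v$ is
fixed by $G(V')$. Therefore $w\in C_t$ is fixed by $G(V')$. Since $V'$ is arbitrary, $P(U)$ preserves the range of $P(V)$.
The two projections thus commute, and their product is $P(U\cup V)$ by Lemma \ref{basic}(1).
\end{proof}

\noindent{\it Proof of Theorem \ref{support}.}
We follow the usual construction of a random closed set \cite{Math}. Let $(U_j)$ be a countable base of $M$.
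The commuting projections $P(U_j)$ have a joint spectral measure on the space of sequences $\omega_j\in\{0,1\}$.
Let $E$ be its image under the Borel map
$$\omega\mapsto X(\omega)=M\setminus\bigcup_{\omega_j=1}U_j .$$
By Proposition \ref{commute}, almost every $\omega$ has the following property: if $U_j$ is covered by finitely many
$U_l$ with $\omega_l=1$, then $\omega_j=1$. For such $\omega$, compactness shows that $X(\omega)\cap U=\emptyset$
if and only if $\omega_j=1$ whenever $\overline{U}_j\subset U$. By Lemma \ref{basic}(1) the projection of this event is $P(U)$.

The sets $\{X\cap U=\emptyset\}$ are closed under finite intersections and generate the Borel $\sigma$-algebra of $\FF$.
This gives uniqueness, and hence equivariance under $G^\infty$. Equivariance extends to $G$ by continuity, as one
sees by integrating continuous functions on $\FF$. \hfill\qed

\begin{lem}\label{position}
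Let $E'$ be an equivariant spectral measure on $M$ acting in $\HH$, and let $x$ be its variable.
Then $E'$ commutes with $E$, and $x\in X$ almost surely.
\end{lem}
\begin{proof}
If $v=P(U)v$, then $E'(U)v=0$ by Lemma \ref{basic}(3). For $g\in G(U)$ the sets $gA$ and $A$ agree outside $U$, so
$\pi(g)E'(A)v=E'(gA)v=E'(A)v$. Hence $E'$ commutes with $P(U)$, and $E'(U)P(U)=0$. Now let $U$ run over a countable base.
\end{proof}

\section{Finiteness of supports}

From now on the $C^1$ topology is essential. This section is devoted to the following result.

\begin{thm}\label{finite}
The support of any representation of $G$ is almost surely finite.
Thus $\HH$ is the direct sum of the invariant subspaces $\HH_k=E(Y_k)\HH$, $k\ge0$.
\end{thm}

In particular, a function $f$ on $M$ acts on $\HH$ by the operator $\sum_{x\in X}f(x)$. On $\HH_1$ this action is
multiplicative, as in the $AW_n$-modules of \cite{BF}. The differentiators of \cite{BF}, which annihilate cuspidal modules,
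also have a counterpart.

\begin{cor}
For every irreducible representation of $G$ there is a $k$ such that
$$(\pi(g_0)-1)\cdots(\pi(g_k)-1)=0$$
whenever $g_i\in G(U_i)$ and the sets $U_0,\ldots,U_k$ are pairwise disjoint.
\end{cor}
\begin{proof}
We have $\HH=\HH_k$ for some $k$. The product is unchanged by multiplication with $\prod_i(1-P(U_i))$.
This is the projection of the event that $X$ meets every $U_i$, so it is zero.
\end{proof}

To prove the theorem, fix a coordinate ball $\Omega\subset\R^n$ whose closure lies in a chart, and let $\Omega'$ be
the concentric ball of half the radius. For small $t$, let $S_t$ be the set of smooth diffeomorphisms $g$ compactly
supported in $\Omega$ with
$$\sup\|Dg-I\|\le e^t-1 .$$
These sets shrink to $1$ in $G$ as $t\to0$, and $S_sS_t\subset S_{s+t}$ by the chain rule. Call $w\in\HH$ {\it regular}
if there is a constant $L$ such that
\begin{equation}
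\|\pi(g)w-w\|^2\le Ls\quad\text{for all small } s \text{ and all } g\in S_s .
\label{reg}
\end{equation}

\begin{lem}\label{dense}
Regular vectors are dense in $\HH$.
\end{lem}
\begin{proof}
Apply Lemma \ref{convex} to any $v\in\HH$. By continuity, $w_t\to v$ as $t\to0$. The monotone function $\psi$ is
differentiable at almost every $t$, and for such $t$ the vector $w_t$ is regular by \eqref{cv2}.
\end{proof}

For a smooth vector field $\xi$ compactly supported in the unit ball of $\R^n$, put
$$\xi_{x,r}(y)=r\,\xi\Big(\frac{y-x}{r}\Big).$$
This field is supported in $B(x,r)$, and $\sup\|D\xi_{x,r}\|$ depends neither on $x$ nor on $r$.

\begin{lem}\label{average}
For each such $\xi$ and each regular $w$ there is a constant $C$ such that, for small $r$,
$$\int_{\Omega'}\|\pi(\exp\xi_{x,r})w-w\|\,dx\le C\,r^{n/6}.$$
\end{lem}
\begin{proof}
Constants denoted by $C$ depend only on $\xi$, $w$ and $\Omega$. Let $x_1,\ldots,x_\ell$ be the points of $\Omega'$ in a
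translate of the lattice $2r\Z^n$, so that $\ell\le Cr^{-n}$. For a large integer $m$ put
$$u_j=\pi\big(\exp(\xi_{x_j,r}/m)\big),\qquad A_j=\tfrac12(1+u_j),\qquad w'=A_1\cdots A_\ell\, w .$$
The $u_j$ commute, because the balls $B(x_j,r)$ are disjoint. For the same reason a product of distinct diffeomorphisms
$\exp(\xi_{x_j,r}/m)$ lies in $S_{c/m}$, where $c=\sup\|D\xi\|$. The vector $w'$ is an average of images of $w$ under such
products, so \eqref{reg} gives $\|w'-w\|\le Cm^{-1/2}$.

Put $z_j=A_1\cdots A_jw$ and $z_0=w$. The $A_j$ are commuting contractions, hence
$$\|(u_j-1)w'\|^2\le\|(u_j-1)z_{j-1}\|^2=4(\|z_{j-1}\|^2-\|z_j\|^2).$$
Summing over $j$ we get $\sum_j\|(u_j-1)w'\|^2\le4\|w\|^2$. Therefore
$$\sum_j\|(u_j^m-1)w\|\le2\ell\,\|w'-w\|+m\sum_j\|(u_j-1)w'\|\le C\big(\ell\, m^{-1/2}+m\,\ell^{1/2}\big).$$
Integration over the translates of the lattice bounds the integral in the lemma by $C(m^{-1/2}+m\,r^{n/2})$.
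Take $m=\lceil r^{-n/3}\rceil$.
\end{proof}

\begin{prp}\label{vacuum}
For each $x\in M$, almost surely $x\notin X$.
\end{prp}
\begin{proof}
Choose a smooth field $\eta$, compactly supported in the unit ball, with $\eta(y)=-y\log2$ for $|y|\le\frac12$.
Put $h_{x,r}=\exp\eta_{x,r}$. On $B(x,r/2)$ this is the homothety with center $x$ and ratio $\frac12$.
Let $\Xi$ be a countable dense set of smooth fields compactly supported in $B(0,\frac12)$. If $g$ is a word in the
symbols $(\exp\xi)^{\pm1}$, $\xi\in\Xi$, let $g_{x,r}\in G$ be the same word in the elements $(\exp\xi_{x,r})^{\pm1}$. Then
\begin{equation}
g_{x,r}=h_{x,r}^{-1}\,g_{x,r/2}\,h_{x,r},
\label{conj}
\end{equation}
and by Lemma \ref{basic}(1) the elements $g_{x,r}$ are dense in $G(B(x,r/2))$.

Fix a regular $w$. The function $\Delta(g)=\|\pi(g)w-w\|$ is subadditive, and $\Delta(g^{-1})=\Delta(g)$.
Put $r_i=2^{-i}$, for large $i$. By Lemma \ref{average}, for almost every $x\in\Omega'$ the series $\sum_i\Delta(h_{x,r_i})$ converges,
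and so does $\sum_i\Delta(\exp\xi_{x,r_i})$ for every $\xi\in\Xi$. For such $x$ we have $\Delta(g_{x,r_l})\to0$ as $l\to\infty$,
for every word $g$. Iterating \eqref{conj}, we obtain
$$\Delta(g_{x,r_i})\le\Delta(g_{x,r_l})+2\sum_{j=i}^{l-1}\Delta(h_{x,r_j}),\qquad\text{so}\qquad
\Delta(g_{x,r_i})\le2\sum_{j\ge i}\Delta(h_{x,r_j}).$$
The last bound does not depend on $g$. It holds on the whole group $G(B(x,r_i/2))$, and passing to the closed convex hull of the orbit
of $w$ gives \eqref{key}. Consequently $P(B(x,r))w\to w$ as $r\to0$, for almost every $x$.

By Lemma \ref{dense} we may take a countable dense set of regular vectors and a point $x$ that works for all of them.
Then $E\{x\notin X\}=\lim_{r\to0}P(B(x,r))=1$. By equivariance the same holds at every point of $M$.
\end{proof}

Next we count occupied balls. Fix a unit vector $v$ and let $\mu=\langle E(\cdot)v,v\rangle$.

\begin{prp}\label{tight}
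For every $\eps>0$ there is an $R$ with the following property. For any finite family of disjoint balls
$B(x_j,r)\subset\Omega$, the number $\nu(X)$ of those that meet $X$ satisfies $\mu\{\nu\ge R\}\le2\eps$.
\end{prp}
\begin{proof}
Choose a small $\delta>0$ such that $\|\pi(g)v-v\|\le\eps$ for all $g\in S_{2\delta}$. Put
$$\kappa(s)=\frac1{2\pi}\int_0^{2\pi}\sqrt{1+s\cos t}\;dt .$$
By strict concavity of the square root, $\kappa(\delta)<1$. We will prove that
\begin{equation}
\int\kappa(\delta)^{\nu(X)}\,d\mu(X)\ge1-\eps .
\label{gap}
\end{equation}
Then any $R$ with $\kappa(\delta)^R\le\frac12$ has the required property.

Let $\rho_j(X)$ be the supremum of all $t\in[0,1]$ with $B(x_j,tr)\cap X=\emptyset$. By Proposition \ref{vacuum},
almost surely every $\rho_j$ is positive. So $\rho=(\rho_j)$ takes values in the union of the open cubes $(0,1)^A$,
where $A$ is the set of indices with $\rho_j<1$ and $|A|=\nu$. A radial diffeomorphism $\hat\phi$ of the $j$-th ball replaces $\rho_j$
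by $\phi(\rho_j)$ and leaves the other coordinates unchanged. By Lemma \ref{ac}, the distribution of $\rho$ under $\mu$ has a density
$f_A$ on each cube.

Take a smooth function $0\le\chi\le1$ with compact support in $(0,1)$, and put
$$\phi_p(t)=t+\frac{\delta}{p}\,\chi(t)\sin pt .$$
Let $g_p$ act as $\hat\phi_p$ in every ball. Since $\sup\|Dg_p-I\|\le\sup|\phi_p'-1|\le\delta+O(1/p)$, we have $g_p\in S_{2\delta}$
for large $p$. By the Cauchy--Schwarz inequality, the inner product of two vectors is bounded by the Hellinger integral
of their distributions. Hence
$$1-\eps\le|\langle\pi(g_p)v,v\rangle|\le
\sum_A\int_{(0,1)^A}\sqrt{f_A(\rho)\,f_A(\phi_p\rho)}\;\prod_{j\in A}\sqrt{\phi_p'(\rho_j)}\;d\rho ,$$
where $\phi_p$ is applied to each coordinate.

Let $p\to\infty$. The maps $\phi_p$ tend uniformly to the identity, with derivatives bounded above and away from zero.
Therefore $\sqrt{f_A}\circ\phi_p\to\sqrt{f_A}$ in $L^2$. The product of square roots converges weak-$*$ in $L^\infty$ to
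$\prod_{j\in A}\kappa(\delta\chi(\rho_j))$. Thus
$$1-\eps\le\sum_A\int_{(0,1)^A} f_A(\rho)\prod_{j\in A}\kappa(\delta\chi(\rho_j))\,d\rho .$$
Letting $\chi$ increase to $1$, we obtain \eqref{gap}.
\end{proof}

\noindent{\it Proof of Theorem \ref{finite}.}
For small $r$, cover $\Omega'$ by the balls of radius $r$ that meet it and have centers in $\frac{r}{\sqrt n}\Z^n$.
They lie in $\Omega$ and split into $q$ families of disjoint balls, where $q$ depends only on $n$. Let $R$ be as in Proposition \ref{tight}.
If $X\cap\Omega'$ is infinite, then for all sufficiently small $r$ the set $X$ meets at least $R$ balls of one of the families.
By Fatou's lemma,
$$\mu\{X\cap\Omega'\text{ is infinite}\}\le2q\eps .$$
Here $\eps$ and $v$ are arbitrary, and $M$ is covered by finitely many sets of the form $\Omega'$. \hfill\qed

\section{Induced representations}

We now identify the summands $\HH_k$.

\begin{thm}\label{induced}
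If the support of $\pi$ almost surely consists of $k$ points, then $\pi\cong T_k(\sigma)$ for a representation $\sigma$ of $L_k$.
\end{thm}

Mackey's imprimitivity theorem does not apply, since $G$ is not locally compact. We construct the fiber directly.
The case $k=0$ follows from Lemma \ref{Nk}, so let $k\ge1$ and write $o=o_k$.

By Lemma \ref{ac}, for $v,w\in\HH$ the measure $\langle E(\cdot)v,w\rangle$ on $Y_k$ has a density $(v,w)$ with respect to $\lambda$.
Equivariance means that
\begin{equation}
J(g,y)\,(\pi(g)v,\pi(g)w)(gy)=(v,w)(y).
\label{dens}
\end{equation}
Put $\|v\|_\infty={\rm ess\,sup}\,(v,v)^{1/2}$.

\begin{dfn}
Let $\DD$ be the space of all $v\in\HH$ such that $(v,v)$ has compact support in $Y_k$, $\|v\|_\infty<\infty$, and
$\|\pi(g)v-v\|_\infty\to0$ as $g\to1$.
\end{dfn}

This space is stable under $G$ and under multiplication by continuous functions on $Y_k$.

\begin{lem}\label{local}
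If $g$ and $g'$ are close enough to $1$ and coincide on an open set $V$, then
$\pi(g)E\{X\subset V\}=\pi(g')E\{X\subset V\}$.
\end{lem}
\begin{proof}
Let $g^{-1}g'\in\OO$. By Lemma \ref{basic}(2), this element fixes the range of $P(U)$ for every open $U\supset M\setminus V$.
As $U$ shrinks to $M\setminus V$, these projections increase to $E\{X\subset V\}$.
\end{proof}

\begin{prp}\label{Ddense}
The space $\DD$ is dense in $\HH$.
\end{prp}
\begin{proof}
Choose disjoint charts $\Omega_1,\ldots,\Omega_k$, each identified with $B(0,6)\subset\R^n$. The sets
$W_s=B(0,s)^k\subset\R^{nk}$ are then open subsets of $Y_k$. On $W_5$ the measure $\lambda$ is comparable with Lebesgue measure.
Let $\zeta$ be a smooth function that equals $1$ on $B(0,4)$ and is supported in $B(0,5)$. For small $a=(a_1,\ldots,a_k)\in\R^{nk}$
let $\tau_a\in G$ act by $x\mapsto x+\zeta(x)a_i$ on $\Omega_i$ and trivially elsewhere.
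Fix $a_0<\frac14$ so small that Lemma \ref{local} applies to the short products formed below from elements $\tau_a$ with $|a|<2a_0$
and elements close to $1$.

Let $v\in E(W_1)\HH$. For a smooth function $\chi$ supported in $|a|<2a_0$ put
$$v_\chi=\int\chi(a)\,\pi(\tau_a)v\,da .$$
The vectors $v_\chi$ with $\chi$ supported in $|a|<a_0$ approximate $v$, and the sets of the form $W_1$ cover $Y_k$.
It is thus enough to show that these vectors lie in $\DD$. They are supported in $W_{3/2}$.

Let $y=(y_1,\ldots,y_k)\in W_2$, and let $Q=\prod Q_i$ be the open cube with center $y$ and small side $r$.
Suppose that $z_a$ is a family of vectors of norm at most $K$, periodic under the lattice $\Lambda=4r\Z^{nk}$.
We claim that, whenever the integral exists,
\begin{equation}
\Big\|\int\chi(a)\,\pi(\tau_a)E(Q-a)z_a\,da\Big\|\le K\,(4r)^{nk/2}\,\|\chi\|_{L^2}.
\label{cube}
\end{equation}
Indeed, the cubes $Q-a$ with $a\in b+\Lambda$ are disjoint, so
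$$\sum_{a\in b+\Lambda}|\chi(a)|\,\|E(Q-a)z_b\|\le K\Big(\sum_{a\in b+\Lambda}|\chi(a)|^2\Big)^{1/2}.$$
Integrate over $b\in[0,4r)^{nk}$ and apply the Cauchy--Schwarz inequality to get \eqref{cube}.

Since $E(Q)\pi(\tau_a)=\pi(\tau_a)E(Q-a)$, the choice $z_a=v$ gives
\begin{equation}
\|E(Q)v_\chi\|\le\|v\|\,(4r)^{nk/2}\,\|\chi\|_{L^2}.
\label{sup}
\end{equation}
The volume of $Q$ is $r^{nk}$, so $\|v_\chi\|_\infty<\infty$ by the Lebesgue differentiation theorem.

Now let $\chi$ be supported in $|a|<a_0$, and let $g$ be within a small $C^1$ distance $\delta$ of $1$.
Put $c=gy-y\in\R^{nk}$ and write $g=\tau_cg_0$. Then $g_0$ fixes every $y_i$. By Lemma \ref{local},
$\pi(\tau_c)^{-1}v_\chi=v_{\chi'}$ with $\chi'(a)=\chi(a+c)$. Hence
\begin{equation}
\pi(g)^{-1}v_\chi-v_\chi=(\pi(g_0)^{-1}-1)v_{\chi'}+v_{\chi'-\chi}.
\label{split}
\end{equation}
The second term is controlled by \eqref{sup}. To treat the first, we repeat the germ of $g_0$ periodically. Put
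$$u_i(s)=\theta(s/r)\,\big(g_0(y_i+s)-y_i-s\big).$$
Because $g_0$ fixes $y_i$, the $C^1$ norm of $u_i$ is at most $C\delta$, with $C$ independent of $r$, $y$ and $g$.
For $b\in\R^{nk}/\Lambda$ define $g^b$ on $\Omega_i$ by
$$g^b(x)=x+\sum_{a_i\in b_i+4r\Z^n,\ |a_i|<1}u_i(x+a_i-y_i),$$
and as the identity elsewhere. The summands have disjoint supports, so $g^b$ is a diffeomorphism within $C^1$ distance $C\delta$ of $1$.
For $|a|<2a_0$, the element $g^a$ coincides with $\tau_a^{-1}g_0\tau_a$ on $\bigcup_i(Q_i-a_i)$.
The adjoint of the identity in Lemma \ref{local} now gives
$$E(Q)(\pi(g_0)^{-1}-1)\pi(\tau_a)v=\pi(\tau_a)E(Q-a)z_a,\qquad z_a=(\pi(g^a)^{-1}-1)v .$$
The family $z_a$ is $\Lambda$-periodic. Its norm is at most $\omega(C\delta)$, where $\omega$ is the modulus of continuity of
$g\mapsto\pi(g)v$ at $1$. From \eqref{cube}, \eqref{sup} and \eqref{split} we obtain
$$\|E(Q)(\pi(g)^{-1}v_\chi-v_\chi)\|\le(4r)^{nk/2}\Big(\omega(C\delta)\|\chi\|_{L^2}+\|v\|\,\|\chi'-\chi\|_{L^2}\Big).$$
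The expression in brackets does not depend on $r$, and it tends to zero with $\delta$ uniformly in $y\in W_2$.
The vector $\pi(g)^{-1}v_\chi-v_\chi$ is supported in $W_2$. By Lebesgue differentiation,
$\|\pi(g)^{-1}v_\chi-v_\chi\|_\infty\to0$ as $g\to1$.
\end{proof}

\noindent{\it Proof of Theorem \ref{induced}.}
Let $v,w\in\DD$. By \eqref{dens} applied to the elements $\tau_a$, small translates of the function $(v,w)$ converge to it locally in
$L^\infty$. It is therefore a locally uniform limit of its mollifications, and we may take it to be continuous.

Let $\KK$ be the Hausdorff completion of $\DD$ for the form $(v,w)(o)$, and let $[v]$ be the class of $v$. Then $\|[v]\|\le\|v\|_\infty$.
By \eqref{dens} and the definition of $\DD$, the formula
$$\sigma(h)[v]=J(h,o)^{1/2}\,[\pi(h)v],\qquad h\in H_k,$$
defines a continuous unitary representation of $H_k$. If $h\in G(U)$ and $\overline U\cap o=\emptyset$, then $P(U)(\pi(h)v-v)=0$.
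So $\pi(h)v-v$ vanishes near $o$, and $\sigma(h)=1$. By Lemma \ref{Nk}, $\sigma$ factors through $L_k$.

For $v\in\DD$ put
$$f_v(g)=J(g,o)^{-1/2}\,[\pi(g)^{-1}v].$$
This function is continuous and satisfies $f_v(gh)=\sigma(h)^{-1}f_v(g)$, so it is a section of $G\times_{H_k}\KK$.
By \eqref{dens}, $\|f_v(g)\|^2=(v,v)(go)$. Thus $v\mapsto f_v$ is an isometry, and it intertwines $\pi$ with $T_k(\sigma)$.
By Proposition \ref{Ddense} it extends to $\HH$. The sections $f_v$ form a module over the continuous functions on $Y_k$, and their
values are dense in every fiber. By a partition of unity they are dense in $T_k(\sigma)$. Hence the isometry is onto, and in
particular $\KK$ is separable. \hfill\qed

\section{Classification of unitary representations of diffeomorphism groups}

We can now assemble the classification. Below, $\Hom$ denotes the space of bounded intertwining operators.

\begin{thm}\label{main}
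(1) Every representation of $G$ is equivalent to $\bigoplus_{k\ge0}T_k(\sigma_k)$ for some representations $\sigma_k$ of $L_k$.

(2) We have $\Hom_G(T_k(\sigma),T_l(\sigma'))=0$ for $k\ne l$, and the natural map
$$\Hom_{L_k}(\sigma,\sigma')\rightarrow\Hom_G(T_k(\sigma),T_k(\sigma'))$$
is bijective.

(3) The map $(k,\sigma)\mapsto T_k(\sigma)$ is a bijection from the disjoint union of the unitary duals of the groups $L_k$
onto the unitary dual of $G$.
\end{thm}
\begin{proof}
Part (1) follows from Theorems \ref{finite} and \ref{induced}, and part (3) follows from (1) and (2).

For (2), we first check that the measure $E$ of $T_k(\sigma)$ is given by multiplication by characteristic functions on $Y_k$.
Let $g\in G(U)$, and let $y=g_1o_k$, $g_1\in G^\infty$, be disjoint from $U$. Then $g_1^{-1}gg_1\in N_k$, so $g$ acts trivially on the fiber at $y$.
Hence a section that vanishes wherever $y\cap U\ne\emptyset$ is fixed by $G(U)$. Conversely, if $f$ is fixed by $G(U)$, then the finite measure
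$\int\|f(y)\|^2\sum_{x\in y}\delta_x\,d\lambda(y)$ on $M$ is $G(U)$-invariant. By Lemma \ref{basic}(3), $f$ vanishes almost everywhere on
$\{y\cap U\ne\emptyset\}$. The uniqueness in Theorem \ref{support} proves the claim.

Next, the construction of Section 5 applied to $T_k(\sigma)$ returns $\sigma$. Indeed, the continuous sections with compact support lie in $\DD$,
and their classes give an equivariant isometric embedding of the space $\KK$ of $\sigma$ into the new fiber $\KK_1$.
The unitary map $v\mapsto f_v$ takes these sections, which are dense, to sections of the subbundle with fiber $\KK$. So $\KK=\KK_1$.

An intertwining operator $A$ intertwines the projections $P(U)$, and therefore the measures $E$. So $A=0$ if $k\ne l$.
If $k=l$, then $(Av,Av)\le\|A\|^2(v,v)$. Thus $A$ respects the spaces $\DD$ and induces a bounded intertwining operator $A_0$ between the fibers.
Since $f_{Av}=A_0f_v$, the operator $A$ is the image of $A_0$. Injectivity is clear.
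\end{proof}

{\it Manifolds of dimension at least three.} Here everything reduces to the one-point tensor fields.
We write ${\mathbb S}_\Lambda$ for the Schur functor of a Young diagram $\Lambda$, with Hilbert tensor products.

\begin{cor}\label{schur}
Let $G=\tG$ and $n\ge3$. The group $G$ is of type I if and only if $\pi_1(M)$ is virtually abelian.
In this case its irreducible representations are exactly
$${\mathbb S}_{\Lambda_1}(T_1(\sigma_1))\otimes\cdots\otimes{\mathbb S}_{\Lambda_m}(T_1(\sigma_m)),\qquad m\ge0,$$
where the $\sigma_i$ are pairwise inequivalent irreducible representations of $L_1$ and the $\Lambda_i$ are non-empty Young diagrams.
The set of pairs $(\sigma_i,\Lambda_i)$ is determined by the representation.
\end{cor}
\begin{proof}
By Theorem \ref{main}, $G$ is of type I if and only if every $L_k$ is. A discrete group is of type I if and only if it is virtually abelian \cite{Th}.
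Since $\pi_0(L_1)=\pi_1(M)$, the condition is necessary.

Suppose it holds. The group $\pi_1(F_1)$ is finitely generated, and it is an extension of a subgroup of index at most two in $\pi_1(M)$ by a group
of order at most two. So it contains an abelian subgroup $Z$ of finite index. As a discrete normal subgroup of $L_1$, the group $\pi_1(F_1)$
commutes with the identity component $L_1^\circ$. Hence the quotient $L_1^\circ Z$ of $L_1^\circ\times Z$ is open and of finite index in $L_1$.
The group $L_1^\circ$ is a product of $\R$ and a connected semisimple group with finite center, and so is of type I \cite{HC}.
Type I is preserved by finite products, quotients and finite extensions. Therefore every $L_k=L_1\wr S_k$ is of type I.

The diagonals in $M^k$ have measure zero, so Proposition \ref{Lk}(2) gives
$$T_1(\sigma_1)\otimes\cdots\otimes T_1(\sigma_k)\cong T_k\big(\Ind_{L_1^k}^{L_k}\,\sigma_1\boxtimes\cdots\boxtimes\sigma_k\big)$$
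for any representations $\sigma_i$ of $L_1$. Let the $\sigma_i$ be irreducible. By Mackey's theory of group extensions \cite{Mac},
every irreducible representation of $L_k$ occurs in the induced representation on the right for a unique unordered $k$-tuple of classes $\sigma_i$.
The commutant of that representation is the group algebra of the permutations of equivalent factors. Its minimal projections cut out the
stated products of Schur functors.
\end{proof}

\begin{example}
Let $G=\tG$. For a simply connected $M$ of dimension $n\ge3$, the group $L_1$ is $GL_n^+(\R)$ or its double cover.
The remaining problem is finite-dimensional, and for $GL_n(\R)$ it was solved by Vogan \cite{Vog}.

For the circle, Proposition \ref{Lk} gives $L_k=\R^k\rtimes\Z$ for $k\ge1$, where $\Z$ permutes the coordinates cyclically.
These groups are virtually abelian. So $G$ is of type I, and all its irreducible representations act on sections of bundles of finite rank.

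For a surface, $\pi_0(L_k)$ is the surface braid group on $k$ strands. For large $k$ it is not virtually abelian, and so $G$ is not of type I.
\end{example}

{\it Quasi-invariant measures.} The measures of Ismagilov and Shavgulidze have no analogues for the full $C^1$ group.

\begin{cor}
Let $G$ act in a Borel way on a standard Borel space with a quasi-invariant probability measure, and let $x_1,x_2,\ldots$ be equivariant
Borel maps from this space to $M$. Then the set $\{x_1,x_2,\ldots\}$ is almost surely finite. In particular, no probability measure on the
group of homeomorphisms of $M$ is quasi-invariant under left translations by $G$.
\end{cor}
\begin{proof}
The associated representation on $L^2$ is a Borel homomorphism of Polish groups, hence continuous. By Lemma \ref{position}, all $x_j$ lie in $X$
almost surely, and $X$ is finite by Theorem \ref{finite}. For the last claim, evaluate homeomorphisms at a sequence of distinct points.
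\end{proof}

{\it Higher smoothness.} We end with a variant of Ismagilov's construction \cite{Ism1}, which shows that Theorem \ref{finite} is sharp on the H\"older scale.

\begin{example}\label{holder}
Let $0<\alpha<1$. For a frame $p$ at a point $x$, put $e_p(z)=\exp_x(pz)$, $z\in\R^n$. Fix a smooth compactly supported half-density $f$ on $\R^n$
of norm one. For large $j$, transport it by the map $z\mapsto e_p(2^{-j}z)$ to a unit vector $f_{p,j}$ in the space $L^2(M)$ of half-densities.
Let $\KK_p$ be the infinite tensor product of copies of $L^2(M)$ along the sequence $(f_{p,j})_j$.

For $g\in G^\infty$, the map $e_{gp}^{-1}\,g\,e_p$ has the same $1$-jet at $0$ as the identity. After conjugation by the dilation with ratio $2^j$ it is
within $O(2^{-j\alpha})$ of the identity in $C^1$ on any fixed ball. Hence
$$\|gf_{p,j}-f_{gp,j}\|=O(2^{-j\alpha}),$$
uniformly for $p$ in a compact set and $g$ in a small $C^{1+\alpha}$ neighborhood of a given element.
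This bound is summable, so $g$ defines a unitary map $\KK_p\to\KK_{gp}$. We obtain a representation of $G^\infty$ on the square integrable
half-densities on the frame bundle with values in the field $(\KK_p)$. By the same bound and dominated convergence, it is continuous in the
$C^{1+\alpha}$ topology.

The position variables $x_1,x_2,\ldots$ of the tensor factors commute, are equivariant and are almost surely distinct.
By Lemma \ref{position}, the support of this representation is almost surely infinite.
\end{example}

\end{document}
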